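\documentclass[12pt]{article}
\usepackage{a4,amsthm,amsfonts,amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NG}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\,\mathrm{d}}

\begin{document}
\title{Minimizers of a single graph density are universal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Erd\H os--Rademacher problem asks for the minimum density of a fixed graph $H$ in graphs of a given edge density. We construct one graph $H$ for which the solutions of this problem are arbitrarily complex: for every graphon $W_F$, there is an edge density at which the graphon minimizing the density of $H$ is unique and contains $W_F$ between two of its parts. Hence, every graphon is contained in a graphon forced by just two densities, those of $K_2$ and $H$. It also follows that the unique minimizer can have a space of typical vertices of infinite dimension, and that the minimum density of $H$ is non-analytic at uncountably many edge densities.
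\end{abstract}

\section{Introduction}

The theory of graph limits~\cite{book} turns asymptotic questions about dense graphs into optimization problems over graphons. One of its basic aims is to understand what the solutions of such problems can look like. This led Lov\'asz and Szegedy~\cite{LS11} to study finitely forcible graphons, i.e., graphons determined by finitely many subgraph densities. Constant graphons~\cite{CGW} and step graphons~\cite{LSos} have this property, and it was conjectured in~\cite{LS11} that every finitely forcible graphon has a compact and finite dimensional space of typical vertices.

Both conjectures are false. The first was disproved by Glebov, Kr\'al' and Volec~\cite{GKV}, and the second by Glebov, Klimo\v sov\'a and Kr\'al'~\cite{GKK}, whose graphon has a Hilbert cube in its space of typical vertices. Cooper, Kr\'al' and Martins~\cite{CKM} then proved that every graphon is a subgraphon of a finitely forcible graphon; see~\cite{CKKN,GKL,KLNS,Zhang} for related results. These constructions prescribe long lists of densities. The extremal problems that they yield have objective functions with coefficients of both signs, and the coefficients or the prescribed densities are tailored to the graphon. They leave open whether the classical problems of extremal graph theory, which motivated the conjectures, have simple solutions.

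In this paper we consider one of the oldest such problems. For a graph $H$, let
\[g_H(p)=\min\{t(H,W)\ |\ W\text{ is a graphon with }t(K_2,W)=p\}.\]
Determining $g_H$ is known as the Erd\H os--Rademacher problem. For cliques, it was solved by Razborov~\cite{Raz}, Nikiforov~\cite{Nik} and Reiher~\cite{Rei}: the function $g_H$ is piecewise algebraic and the minimum is attained by complete multipartite graphons. Results on odd cycles can be found in~\cite{BDLP,IKY}. For bipartite $H$, Sidorenko's conjecture predicted that constant graphons are optimal; a counterexample was announced recently~\cite{OAI}. We are not aware of an earlier example of $H$ and $p$ for which no step graphon is optimal. Our main result is that a single graph $H$ exhibits all possible complexity.

\begin{theorem}\label{thm:main}
There exists a graph $H$ with the following property. For every graphon $W_F$, there is $p\in(0,1)$ such that, up to weak isomorphism, exactly one graphon $W$ satisfies $t(K_2,W)=p$ and $t(H,W)=g_H(p)$, and $W_F$ is the subgraphon of $W$ induced by $S\times T$ for two disjoint sets $S$ and $T$.
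\end{theorem}

\noindent In terms of finite graphs, every sequence of graphs with edge density tending to $p$ and with asymptotically the fewest copies of $H$ converges to $W$.

\begin{corollary}\label{cor:main}
The graph $H$ from Theorem~\ref{thm:main} has the following properties.
\begin{enumerate}
\item[(a)] Every graphon is a subgraphon of a graphon that is determined by the densities of $K_2$ and $H$.
\item[(b)] For some $p$, the minimizer $W$ is unique and both $T(W)$ and $\overline T(W)$ contain a subspace homeomorphic to $[0,1]^\infty$.
\item[(c)] There are uncountably many points at which $g_H$ is not analytic.
\end{enumerate}
\end{corollary}

\noindent The number two in (a) is best possible, since a single homomorphism density can determine only the constant graphons $0$ and $1$. We point out two features of the construction. The graphon $W_F$ appears between two disjoint sets, while in~\cite{CKM} it appears on a set $S\times S$. The graph $H$ is disconnected: it consists of one connected graph and many triangles.

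The main obstacle in the proof is that $t(H,\cdot)$ is a single monomial. It is monotone, and no non-edge can be tested, so the sums of squares that underlie the method of decorated constraints from~\cite{GKK,GKV} are not available. Moreover, each error term must be cancelled exactly, because an arbitrarily small perturbation of the objective moves the minimizer.

We finish with an informal outline. In Section~\ref{sec:frame}, we construct a rigid triangle-free graph and a family of kernels supported on it, which we call models. A few tiles of a model carry arbitrary data. In Section~\ref{sec:constraints}, we give constraints that decode the data from one real number. The ideas of storing a graphon in one number and of finishing with the density of $C_4$ come from~\cite{CKM}, but we need a bipartite version and give a separate short proof. Section~\ref{sec:positive} is the core of the paper. We show that, for essentially every graph, some combination of densities with \emph{positive} coefficients involves this graph and is minimized by all models at once. Such combinations absorb the negative coefficients of any constraint. In Section~\ref{sec:single}, we pass to a single graph. The triangles of $H$ force the minimizer to be the join of independent sets and a triangle-free graphon $U$, by a theorem of Pikhurko and Razborov~\cite{PR}. The remaining component of $H$ then evaluates a prescribed positive combination on $U$.

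\section{Definitions}\label{sec:def}

A \emph{kernel} is a bounded symmetric measurable function on $[0,1]^2$, and a \emph{graphon} is a kernel with values in $[0,1]$. Identities between functions are understood almost everywhere. The \emph{density} of a graph $F$ in a kernel $U$ is
\[t(F,U)=\int\prod_{ij\in E(F)}U(x_i,x_j)\prod_{i\in V(F)}\dif x_i .\]
A \emph{rooted density} is obtained by leaving some variables unintegrated. Two kernels are \emph{weakly isomorphic} if all their densities agree. A kernel $U$ is \emph{regular} if $\deg(x)=\int U(x,y)\dif y$ is constant, and \emph{triangle-free} if $t(K_3,U)=0$. A graphon $W_F$ is the \emph{subgraphon of $W$ induced by $S\times T$} if $W(x,y)=W_F(\varphi(x),\varphi'(y))$ on $S\times T$ for some maps $\varphi:S\to[0,1]$ and $\varphi':T\to[0,1]$ that preserve the normalized measures.

The space $T(W)$ is the support of the distribution of the row $W(x,\cdot)$ in $L^1$. The space $\overline T(W)$ is its completion in the similarity distance, and the identity map $T(W)\to\overline T(W)$ is continuous and injective~\cite{LS10}.

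We use standard facts from~\cite{book}: uniformly bounded kernels form a compact space in the cut distance, densities are continuous, densities with one root are $L^1$-continuous in the cut norm, and $t(F,U)\ge t(K_2,U)^{e(F)}$ for a tree $F$ and $U\ge0$. For $g\ge2$, the density $t(C_{2g},U)$ is a power of a strictly convex Schatten norm. Hence, replacing $U$ by its conditional expectation with respect to a product $\sigma$-algebra strictly decreases this density unless $U$ is unchanged (cf.~\cite{KLNS}).

The \emph{join} with parameters $\alpha_1,\ldots,\alpha_r,\beta$ and $U$ is the graphon with parts $V_1,\ldots,V_r,V_0$ of measures $\alpha_1,\ldots,\alpha_r,\beta$ that is $1$ between different parts, $0$ inside $V_1,\ldots,V_r$, and a rescaled copy of the graphon $U$ inside $V_0$. The following is Theorem~2.1 of~\cite{PR}, stated for graphons; see also~\cite{KLPS}.

\begin{theorem}[Razborov; Pikhurko and Razborov]\label{thm:PR}
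Let $r\ge1$, $a>b>0$ and $(r+1)a+b=1$. A graphon of edge density $1-(r+1)a^2-b^2$ has the minimum triangle density if and only if it is weakly isomorphic to a join with $\alpha_1=\cdots=\alpha_r=a$, $\beta=a+b$, and $U$ triangle-free of edge density $2ab/(a+b)^2$.
\end{theorem}

A graph is \emph{admissible} if it is bipartite or contains three vertex-disjoint odd cycles. A \emph{positive expression} is a finite combination of densities of admissible graphs with positive rational coefficients. Non-negative rational constants are included, since $t(K_1,\cdot)=1$. Positive expressions are closed under sums and products.

\subsection{Systems and constraints}

A \emph{system} consists of finitely many standard probability spaces, called \emph{left} and \emph{right sorts}, and a bounded function on $X\times Y$, called a \emph{tile}, for each left sort $X$ and right sort $Y$. A \emph{sorted graph} is a bipartite graph whose left and right vertices are assigned left and right sorts. Densities, rooted densities and weak isomorphism of systems are defined in the obvious way.

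A \emph{constraint} is an identity $f=0$, where $f$ is a polynomial with rational coefficients in rooted densities of sorted graphs and in real parameters. We require that no monomial uses an edge between the same two roots twice. Regard $f$ as a function $f(\mathbf x,\mathbf y)$ of the left and the right roots. Then $f=0$ if and only if
\[\int f(\mathbf x,\mathbf y)f(\mathbf x,\mathbf y')f(\mathbf x',\mathbf y)f(\mathbf x',\mathbf y')=0 .\]
So each constraint is equivalent to a polynomial equation in the parameters and in densities of simple sorted graphs without roots (cf.~\cite{LS11}).

\section{The frame and the models}\label{sec:frame}

We use the sorts from Section~\ref{sec:constraints}; their number is an absolute constant.

\subsection{The frame}

Let $n$ be a large odd integer. Take the ladder with rails $a_0\cdots a_n$ and $b_0\cdots b_n$ and rungs $a_ib_i$. Subdivide the edge $a_1a_2$ and each edge $b_{i-1}b_i$ with $i\ne2$. The faces of the ladder become pentagons $\Omega_1,\ldots,\Omega_n$. Let $R$ be the graph obtained by joining $a_0$ and $a_n$ by a new path of length three, the \emph{closing path}.

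For each sort $X$ and each $\alpha\in\FF_2^3$, choose a vertex $a_i$ and call it $(X,\alpha)$. Take $i$ odd for left sorts and even for right sorts, and let the chosen indices differ by at least six from each other and from $0$ and $n$. These vertices are \emph{special}. The \emph{frame} $G$ is obtained from $R$ by joining every left special vertex to every right one. The new edges are also called \emph{special}. Set $\theta=\cos(\pi/5)$.

\begin{lemma}\label{lem:frame}
\begin{enumerate}
\item[(a)] There is no homomorphism from $R$ to $C_5$, but there is one from every proper subgraph of $R$.
\item[(b)] The frame $G$ is triangle-free, and the identity is the only homomorphism from $R$ to $G$.
\item[(c)] Some symmetric non-negative matrix supported on $E(R)$ has a simple eigenvalue $1$ and all other eigenvalues in $(-\theta,\theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The ladder has a homomorphism $\chi$ to $C_5=\mathbb Z_5$, and it is unique up to an automorphism of $C_5$. We can take $\chi(a_i)=0$ for $i=0$ and odd $i\ge3$, and $\chi(a_i)=4$ for even $i\ge2$. Two vertices of $C_5$ are joined by a walk of length three if and only if they are distinct. So $R$ does not map to $C_5$, and it suffices to show that $a_0$ and $a_n$ can receive different colours after deleting any edge $e$ of the ladder.

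If $e$ lies on a rail, the opposite rail contains a bridge $uv$ separating $a_0$ from $a_n$. On the side of $a_n$, we may compose $\chi$ with the reflection fixing $\chi(u)$ or with that fixing $\chi(v)$, and one of them moves $\chi(a_n)$. Next let $e=a_ib_i$ with $0<i<n$. The rails between the neighbouring rungs have lengths $2$ and $4$, or $3$ and $3$. Walks of lengths $2$, $3$ and $4$ from a vertex of $C_5$ have $3$, $4$ and $5$ possible ends. Hence, at least three of the five rotations can be applied to the part starting with the next rung. Finally, if $e$ is the first or the last rung, then $a_0$ or $a_n$ becomes a leaf and can be recoloured.

(b) Special vertices are at distance at least six in $R$. So the only odd cycles of length at most five in $G$ are the pentagons $\Omega_i$. A homomorphism $\varphi:R\to G$ therefore maps pentagons bijectively to pentagons, and consecutive ones to equal or consecutive ones. The special edges respect $\chi$, so $G$ maps to $C_5$ after deleting any edge of the closing path. By (a), $\varphi$ maps the closing path onto itself. Thus $\varphi(\Omega_i)=\Omega_i$ for all $i$, or $\varphi(\Omega_i)=\Omega_{n+1-i}$ for all $i$. The latter is impossible, as $\Omega_2$ and $\Omega_3$ are subdivided on different rails while $\Omega_{n-1}$ and $\Omega_{n-2}$ are not. In the former case, $\varphi$ fixes $\Omega_2$ pointwise, and then also all other vertices.

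(c) Given weights $m_e\ge0$ on $E(R)$ whose sums $w_u$ at the vertices are positive, consider the random walk with transition probabilities $m_{uv}/w_u$. Its matrix is similar to a symmetric non-negative matrix supported on $E(R)$. All eigenvalues exceed $-\theta$ if and only if $\sum_e m_eq_e$ is positive definite, where $q_{uv}(f)=2f_uf_v+\theta(f_u^2+f_v^2)$. The sum of the forms $q_e$ over a triangle is positive definite. The sum over a pentagon is positive semidefinite, and a function in its kernel is determined by its values on any edge.

We claim that $\sum_e m^*_eq_e$ is positive definite for some $m^*\ge0$. Otherwise, the separation theorem gives vectors $f_u$, not all zero, with $2\langle f_u,f_v\rangle+\theta(|f_u|^2+|f_v|^2)\le0$ on all edges. Summing over the pentagons shows that, on the ladder, $f_u$ depends only on $\chi(u)$. In particular, $f_{a_0}=f_{a_n}$. Summing over the closing path then gives $f_{a_0}=0$. But $f_u=0$ implies $f_v=0$ for each neighbour $v$ of $u$, a contradiction.

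Now let $m=\sum_i\eta^i\one_{E(\Omega_i)}+\eta'm^*$ with $0<\eta'\ll\eta\ll1$. The corresponding form is positive definite. As $\eta'\to0$ and then $\eta\to0$, the transition matrix tends to a block triangular matrix. The block of $\Omega_1$ has eigenvalues $1$, $\cos(2\pi/5)$ and $-\theta$. The three new vertices of each further pentagon give a block with eigenvalues $0$ and $\pm1/\sqrt2$. The inner vertices of the closing path give a block with eigenvalues $\pm\mu$, where $|\mu|<\theta$ by the choice of $m^*$. So the second largest eigenvalue is less than $\theta$.
\end{proof}

Consider the symmetric non-negative matrices $A$ supported on $E(R)$ with largest eigenvalue $1$. By (c), we can fix $g\ge2$ such that the minimum of $\operatorname{tr}A^{2g}$ is less than $1+\theta^{2g}$. If the support of $A$ maps to $C_5$, then $A$ has an eigenvalue at most $-\theta$. To see this, place the colours on a circle with adjacent colours at angle $4\pi/5$, and test $A$ on the Perron vector multiplied by the cosines and by the sines of the angles. By (a), every minimizer is therefore positive on all of $E(R)$.

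Write the unit Perron vector of a minimizer as $(\sqrt{w_v})$, and set $d_{uv}=A_{uv}/\sqrt{w_uw_v}$. The step kernel with parts of measures $w_v$ and values $d_{uv}$ has all degrees equal to one. Let $\OO$ be the compact set of all pairs $(w,d)$ obtained in this way. Fix $(w^*,d^*)\in\OO$ and let $U^*$ be its kernel. Fix an integer $M>4$ that exceeds $4d_{uv}$ throughout $\OO$. Let $\KK$ be the space of kernels with values in $[0,M]$ and edge density one.

\begin{lemma}\label{lem:optimal}
Suppose that $U\in\KK$ satisfies $t(C_{2g},U)\le t(C_{2g},U^*)$, and $t(F,U)=0$ for every graph $F$ with no homomorphism to $R$. Then $U$ is a step kernel given by an element of $\OO$.
\end{lemma}

\begin{proof}
Random graphs sampled from $U/M$ map to $R$ almost surely. Weak limits of their colour classes give functions $f_v\ge0$ with sum one such that $\iint f_u(x)U(x,y)f_v(y)=0$ for $uv\notin E(R)$. Colour each $x$ by some $v$ with $f_v(x)>0$. Let $w_v$ be the measures of the colour classes and $d_{uv}$ the averages of $U$ between them. The matrix $A_{uv}=\sqrt{w_uw_v}\,d_{uv}$ is supported on $E(R)$ and has Rayleigh quotient one at $\sqrt w$. Its largest eigenvalue $\lambda$ is thus at least one, and
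$t(C_{2g},U)\ge\operatorname{tr}A^{2g}\ge\lambda^{2g}t(C_{2g},U^*)$.
So equality holds throughout, which gives the claim.
\end{proof}

\subsection{The models}

A \emph{base point} consists of positive rationals $w^0_v$, $v\in V(G)$, with sum one, and positive rationals $d^0_{uv}$, $uv\in E(G)$, such that $\sum_vd^0_{uv}w^0_v=1$ for every $u$, and all special edges have the same value $d^0_{uv}=\eps$. There are base points arbitrarily close to $(w^*,d^*)$. Indeed, choose $w^0$ close to $w^*$ and $\eps$ close to zero, and solve the linear equations for the other values; they have full rank because $R$ is connected and not bipartite. A sufficiently close base point will be fixed in Subsection~\ref{sub:global}.

A system $\Delta$ is \emph{balanced} if its values lie in $[-\eps,M-\eps]$ and all rows and columns of each tile have integral zero. For $\alpha,\beta\in\FF_2^3$, let $\sigma_{\alpha\beta}=1$ if $\alpha\cdot\beta=0$, and $\sigma_{\alpha\beta}=-\eps/M$ otherwise. The \emph{model} $U[\Delta]$ of a balanced system $\Delta$ has parts $V_v$ of measures $w^0_v$, $v\in V(G)$. It is equal to $d^0_{uv}$ on $V_u\times V_v$ for $uv\in E(R)$, and to zero for $uv\notin E(G)$. The part $V_{(X,\alpha)}$ is a copy of the sort $X$, and
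\[U[\Delta]=\eps+\sigma_{\alpha\beta}\Delta_{XY}\qquad\text{on }V_{(X,\alpha)}\times V_{(Y,\beta)}.\]
Every model belongs to $\KK$ and is regular and triangle-free. As the base point tends to $(w^*,d^*)$, all models tend to $U^*$, uniformly in $\Delta$.

\section{Constraints}\label{sec:constraints}

\subsection{Decoding a graphon from a real number}

\begin{lemma}\label{lem:decode}
There is a finite set of constraints with one parameter $z_0$, on systems with values in $[0,1]$, with the following properties. For every graphon $W_F$, there is $z_0\in[-1,1]$ for which the constraints have a unique solution up to weak isomorphism, and one tile of this solution is $W_F$. For a dense set of values $z_0$, there is no solution.
\end{lemma}

\begin{proof}
We start with three simple devices.

\emph{Coordinates.} Let $\Theta$ be the tile between a left sort $X$ and a right sort $Y$. Set $a(x)=\int\Theta(x,y)\dif y$ and $k(x,x')=\int\Theta(x,y)(1-\Theta(x',y))\dif y$. Impose
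\[k(x,x')k(x',x)=0,\qquad\textstyle\int a=\frac12,\qquad\int a^2=\frac13,\qquad\iint k=\frac16 .\]
Since $k(x,x')-k(x',x)=a(x)-a(x')$, we have $k(x,x')=\max(a(x)-a(x'),0)$. If $\bar a$ is the non-decreasing rearrangement of $a$, then $\iint k=\int(2t-1)\bar a(t)\dif t$. Hence $\int(\bar a(t)-t)^2\dif t=0$, i.e., $a$ is uniformly distributed. The same constraints for $1-\Theta$ with the sides exchanged make $b(y)=\int(1-\Theta(x,y))\dif x$ uniform. The constraint $\int\Theta(x,y)b(y)\dif y=a(x)^2/2$ then forces $\Theta=\one[b<a]$. This is a bipartite form of the forcing of the half-graphon~\cite{DHJ,LS11}. Using a private partner sort, we can thus give any sort a uniform \emph{coordinate}, denoted by $a$ on left sorts and by $b$ on right sorts.

\emph{Thresholds.} Let $Y$ have a coordinate, and let $u:X\to[0,1]$ be a polynomial in rooted densities. The constraints $\int\Theta(x,y)\dif y=u(x)$ and $\int\Theta(x,y)b(y)\dif y=u(x)^2/2$ force $\Theta=\one[b<u]$.

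\emph{Unknowns.} Take a new sort $Y$ with a coordinate, define $u(x)=\int\Theta(x,y)\dif y$, and impose only the second of these constraints. Then $u$ is an arbitrary function from $X$ to $[0,1]$, and it determines $\Theta$.

The construction has left sorts $A$ and $L$ and right sorts $B,B_1,B_2,B_3$, all with coordinates. Let $Z$ be the tile $A\times B$. All tiles not mentioned below or in the devices are constrained to be zero. Set $\omega_1=\frac{2+i}{2-i}$, $\omega_2=\frac{3+2i}{3-2i}$ and $\omega_3=\frac{4+i}{4-i}$. These numbers are multiplicatively independent, by unique factorization in $\mathbb Z[i]$. By Kronecker's theorem, every tail of the sequence $(\omega_1^k,\omega_2^k,\omega_3^k)$ is dense in the torus. Define a polynomial map on $\mathbb R\times\mathbb C^3=\mathbb R^7$ by
\[\Psi(z,\zeta_1,\zeta_2,\zeta_3)=(2z^2-1,\omega_1\zeta_1,\omega_2\zeta_2,\omega_3\zeta_3),\]
and let $v_0=(z_0,1,1,1)$. Introduce unknowns $v:L\to[-1,1]^7$ and $v':A\to[-1,1]^7$. Force the tiles $L\times B_2$, $A\times B_2$ and $L\times B_3$ to be $\one[b<a]$, and the tile $A\times B_3$ to be $\one[b<a/2]$. For each function $f$ that is a coordinate of $\mathbb R^7$ or its square, impose the following constraints, rooted in $B_2$ and in $B_3$, respectively:
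\begin{align*}
\int_L\one[a\le b]\,f(v)&=\int_A\one[a\le b]\,f(v'),\\
\int_L\one[a\le b]\,\big(f(v)-f(v_0)\big)&=\frac12\int_A\one[a/2\le b]\,\big(f(\Psi(v'))-f(v_0)\big).
\end{align*}
Differentiate them with respect to $b$. Given $a=t$, the vectors $v$ and $v'$ have the same conditional means and variances. These are the means and variances of the constant $v_0$ if $t>1/2$, and those of $\Psi(v')$ given $a=2t$ if $t<1/2$. By induction, both $v$ and $v'$ are equal to $\Psi^k(v_0)=(z_k,\omega_1^k,\omega_2^k,\omega_3^k)$ wherever $2^{-k-1}<a<2^{-k}$.

Write $v=(z,\zeta_1,\zeta_2,\zeta_3)$, $s=(1+\operatorname{Re}\zeta_1)/2$, $t=(1+\operatorname{Re}\zeta_2)/2$ and $c=1+2\operatorname{Re}\zeta_3$. Force the tiles $L\times B_1$, $A\times B_1$ and $L\times B$ to be $\one[b<s]$, $\one[b<a]$ and $\one[b<t]$. Then
\[\Phi_Z(s,t)=t(C_4,Z)+\iint\min(s,a(x))\,\one[b(y)<t]\,Z(x,y)\dif x\dif y\]
is a sum of densities rooted in $L$. The last constraint is $z\,(\Phi_Z(s,t)-c)=3u$, where $u:L\to[0,1]$ is another unknown. It says that
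\begin{equation}\label{eq:sign}
z_k\big(\Phi_Z(s_k,t_k)-c_k\big)\ge0\qquad\text{for all }k\ge0,
\end{equation}
where $(s_k,t_k,c_k)$ is a fixed sequence, dense in $[0,1]^2\times[-1,3]$. Since $0\le\Phi_Z\le2$, there is no solution if $z_k=1$ for all large $k$. Such values $z_0$ are dense in $[-1,1]$, and there is no solution for $|z_0|>1$ either.

Let $W_F$ be a graphon. The map $2z^2-1$ sends both $[-1,0]$ and $[0,1]$ onto $[-1,1]$, so some $z_0$ satisfies \eqref{eq:sign} with $Z=W_F$. This gives a solution. No $z_k$ is zero, for otherwise the sequence would end with ones. If $Z$ comes from any solution for this $z_0$, then \eqref{eq:sign} and continuity give $\Phi_Z=\Phi_{W_F}$. Taking $s=0$, we get $t(C_4,Z)=t(C_4,W_F)$. The remaining values show that $W_F(a,b)$ is the conditional expectation of $Z$ given the coordinates. Therefore $Z=W_F(a,b)$. All other tiles are now determined as functions of the coordinates.
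\end{proof}

\subsection{Balanced systems}\label{sub:balanced}

We next encode the solutions from Lemma~\ref{lem:decode} in balanced systems. Add to the system a new pair of sorts whose tile is constrained to be constant. Its value $s\in[0,1]$ is a free parameter. Let $q\in(1/M,2/M)$, let $\tau\ll\eps/M$ be a positive rational, and let $c_0,c_1$ be rationals such that $0<c_0+c_1s\le\eps$ for all $s\in[0,1]$. For a solution $\mathcal Z$ and $s\in[0,1]$, define a balanced system $\Delta(\mathcal Z,s)$ as follows.

Shrink each sort to a \emph{corner} of measure $\tau$, and add a \emph{bulk} of measure $1-\tau$. Between two corners, $q(\eps+\Delta)$ is the original tile. Extend $\Delta$ in the unique way such that all rows and columns have integral zero, and all points of a bulk have the same row or column. Give each sort $X$ a private partner $X'$ with the \emph{marker} tile
\[\Delta(x,y)=c\,(u(x)-\tau)\,v(y),\]
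where $c=\eps$, the function $u$ is the indicator of the corner, and $v=\pm1$ has mean zero. Finally, add one more pair of sorts with a tile of the same form, but with $1/3$ in place of $\tau$ and with $c=c_0+c_1s$. We call it the \emph{compensator}. All other tiles at the new sorts are zero. This completes the list of sorts, which does not depend on any of the parameters. If $\eps$ is small, then $\Delta(\mathcal Z,s)$ is balanced and $q(\eps+\Delta)\le1$.

\begin{lemma}\label{lem:balanced}
There is a finite set of constraints with parameters $q$ and $z_0$ such that a balanced system with $q(\eps+\Delta)\le1$ satisfies them if and only if it is weakly isomorphic to $\Delta(\mathcal Z,s)$, where $\mathcal Z$ is a solution for $z_0$ and $s\in[0,1]$.
\end{lemma}

\begin{proof}
For a marker tile, let $t_x$ and $t_y$ be the densities of $C_4$ rooted at $x\in X$ and at $y\in X'$. Define $u$ by $t_x=c^4\tau(1-\tau)(\tau^2+(1-2\tau)u(x))$, and impose
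\begin{gather*}
u^2=u,\qquad\textstyle\int u=\tau,\qquad t_y=c^4\tau^2(1-\tau)^2,\\
\Delta(x,y)(u(x')-\tau)=\Delta(x',y)(u(x)-\tau).
\end{gather*}
The last constraint gives $\Delta=c(u-\tau)v$ for some $v$. The third gives $v^2=1$, and $v$ has mean zero because $\Delta$ is balanced. Now the indicators of the corners are rooted densities up to an affine change. So we can impose the constraints of Lemma~\ref{lem:decode} on $q(\eps+\Delta)$ restricted to the corners, and express $s$ through densities. The bulks are forced by $(1-u(x))(1-u(x'))(\Delta(x,y)-\Delta(x',y))=0$ and its analogue for right sorts. The compensator is forced in the same way as the markers, after clearing powers of $c$ from the denominators.
\end{proof}

\section{Positive expressions}\label{sec:positive}

Let $J_j$ be $K_{6,6}$ with $j$ disjoint edges removed, and let $J=\sum_{j=0}^6t(J_j,\cdot)$. This expression will arise as an error term in Section~\ref{sec:single}. The aim of this section is the following theorem.

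\begin{theorem}\label{thm:positive}
There exist a positive expression $P$, an open interval $I\subseteq(0,1/2)$, a closed interval $I'\subseteq I$, $\gamma_0>0$, and a positive analytic function $\phi$ on $I\times[0,\gamma_0]$ such that
\[P(U)+\gamma J(U)\ge\phi(q,\gamma)\]
for every graphon $U$ of edge density $q\in I$ and every $\gamma\in[0,\gamma_0]$. Call $U$ \emph{$(q,\gamma)$-tight} if equality holds. Then the following statements hold.
\begin{enumerate}
\item[(a)] A tight graphon is regular and triangle-free, and it takes values in $(0,1)$ on a set of positive measure.
\item[(b)] For every graphon $W_F$, there is $q\in I'$ such that for every $\gamma$, the $(q,\gamma)$-tight graphon exists, is unique up to weak isomorphism, and has $W_F$ as a subgraphon between two disjoint sets.
\item[(c)] The set of edge densities of tight graphons contains no interval.
\end{enumerate}
\end{theorem}

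\subsection{Counting near the frame}

A \emph{coloured kernel} is a kernel $U$ with values in $[0,2M]$ and edge density one, together with a partition $(V_v)_{v\in V(G)}$ such that $U=0$ on $V_u\times V_v$ whenever $uv\notin E(G)$. Let $w_v$ be the measure of $V_v$, and let $d_{uv}$ be the average of $U$ on the tile $V_u\times V_v$. The kernel is \emph{$\delta$-close} if $|w-w^*|\le\delta$ and each tile, rescaled to the unit square, is within $\delta$ of the constant $d^*_{uv}$ in the cut norm.

In this and the next subsection, $U$ is $\delta$-close and the base point is within $\delta$ of $(w^*,d^*)$. Implicit constants depend neither on $U$ nor on the base point, and $o(\cdot)$ refers to $\delta\to0$.

Let $D=U-d_{uv}$ on $V_u\times V_v$, and let $\bar U_u(x)$ be the average of $U(x,\cdot)$ on $V_u$. Set $\xi=(w-w^0,d-d^0)$ and
\[E_1=\sum_{u,v}\operatorname{Var}_{V_v}\bar U_u,\qquad E_2=\sum_{uv\in E(R)}t(C_4,D_{uv}),\qquad\EE=|\xi|^2+E_1+E_2,\]
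where $D_{uv}$ is the rescaled tile of $D$. Note that $\EE=0$ on all models. We write $\NG$ for any quantity that is $O(E_1)+o(\EE)$.

For a star with centre in $V_v$, let $S(y_1,\ldots,y_k)$ be the average of $\prod_jD(x,y_j)$ over $x\in V_v$. Then $\|S\|_2^2$ is the average of a product of $k$ functions of the form $\int D(x,y)D(x',y)\dif y$. Therefore
\begin{equation}\label{eq:star}
\|S\|_2^2=O(E_1)\ \text{ if }k=1,\qquad\|S\|_2^2=O(E_2)\ \text{ if two edges lie over }E(R).
\end{equation}
The next lemma is in the spirit of the expansions in~\cite{Lsigned}.

\begin{lemma}\label{lem:count}
Let $F$ be a graph with a homomorphism to $R$, and let each vertex range uniformly over the corresponding part. Then the average of $\prod_{e\in E(F)}U$ is
\[\prod_{e\in E(F)}d_e+\sum_{F'}t(F',D)\prod_{e\notin E(F')}d_e+\NG,\]
where $F'$ ranges over the complete bipartite subgraphs of $F$ with at least two vertices on each side. The sum is $O(\EE)$.
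\end{lemma}

\begin{proof}
Expand $U=d+D$, and consider $t(F',D)$ for a connected subgraph $F'$. It is zero for a single edge. If $F'$ has two non-adjacent vertices $x$ and $y$, then $|t(F',D)|=O(\|S_x\|_2\|S_y\|_2)$, where $S_x$ and $S_y$ correspond to their stars. This is $O(\EE)$ by \eqref{eq:star}, and it is $O(E_1)$ if $F'$ is a star. If the triangle-free graph $F'$ is not complete bipartite, it has an induced path $xaby$. Fix the variables of the common neighbours of $x$ and $y$. What remains is a bilinear form in $S_x$ and $S_y$. Its kernel is bounded and has cut norm $o(1)$ because of the edge $ab$, so its operator norm is $o(1)$. Hence $t(F',D)=o(\EE)$. Subgraphs with several non-trivial components contribute $O(\EE^2)$.
\end{proof}

Let $\Pi=t(R,U)/t(R,U[0])$. Let $\rho_v(x)$ be the density of $R$ rooted at $v$, multiplied by $w_v^0/t(R,U[0])$, and set $\rho=\sum_v\rho_v$. By Lemma~\ref{lem:frame}(b), $\rho_v$ is supported on $V_v$. On models, it is the indicator of $V_v$. We write a bar for the value of an expression on the step kernel $(w,d)$. Apply Lemma~\ref{lem:count} to $R$ and to two copies of $R$ sharing a vertex, both of which have girth five. We get
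\begin{equation}\label{eq:rho}
\begin{gathered}
\textstyle\int\rho_v=w^0_v\Pi,\qquad\Pi=\bar\Pi+\NG,\qquad\operatorname{Var}_{V_v}\rho_v=\NG,\\
\|\rho-1\|_2^2=O(|\xi|^2)+\NG .
\end{gathered}
\end{equation}
To \emph{pin} a vertex of a graph to $v$ means to identify it with the vertex $v$ of a private copy of $R$. Up to a constant factor, this inserts the weight $\rho_v$ into the density. Every graph containing $R$ is admissible.

\subsection{Forcing the frame}

Let $k$ be a large integer. We use the following positive expressions $T_i$, which we call \emph{tests}. Each of them is equal to one on all models; the first and the last are scaled accordingly.
\begin{enumerate}
\item For $uv\in E(R)$, the density of $K_{k,k}$ with its sides pinned to $u$ and $v$. Here $\bar T=\bar\Pi^{2k}(d_{uv}/d^0_{uv})^{k^2}$.
\item For a special edge $uv$, the expression $1-\eps+\iint\rho_u(x)U(x,y)\rho_v(y)/(w^0_uw^0_v)$. Here $\bar T=1-\eps+\bar\Pi^2d_{uv}$.
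\item For $v\in V(G)$, the expression $\int\rho_v\deg^k/w^0_v$. Here $\bar T=\bar\Pi\deg_v^k$, where $\deg_v=\sum_ud_{uv}w_u$.
\item For $v\in V(G)$, the density of $R$ with $k$ non-adjacent twins of $v$ added. Here $\bar T=\bar\Pi\,\big((w_v/w^0_v)\prod_{u\in N_R(v)}d_{uv}/d^0_{uv}\big)^k$.
\end{enumerate}
Let $\ell_i(\xi)$ be the linear part of $\bar T_i$. We claim that, for some constant $c>0$,
\begin{equation}\label{eq:tests}
T_i=1+\ell_i(\xi)+O(\EE)\quad\text{and}\quad T_i\ge1+\ell_i(\xi)+c\,e_i-O(|\xi|^2)+\NG,
\end{equation}
where $e_i=t(C_4,D_{uv})$ for tests of the first kind and $e_i=0$ otherwise.

For the second and third kinds, \eqref{eq:rho} gives $T_i=\bar T_i+\NG$. For the other kinds, the first estimate follows from Lemma~\ref{lem:count}. The lower bound for the first kind follows from $t(K_{k,k})\ge t(C_4)^{k^2/4}$, used with the probability measures proportional to $\rho_u$ and $\rho_v$, and from Lemma~\ref{lem:count} for the pinned $C_4$. For the fourth kind, Jensen's inequality reduces the lower bound to the case of one added twin. In that case, each $F'$ in Lemma~\ref{lem:count} has $v$ and its twin as one side, so $t(F',D)$ is the integral of a square.

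Write $T_i^*$ for the tests defined with $(w^*,d^*)$ and $\eps=0$ in place of the base point.

\begin{lemma}\label{lem:tests}
If $k$ is large, the following holds.
\begin{enumerate}
\item[(a)] If $(w,d)\in\OO$ satisfies $\bar T_i^*\le1$ for all $i$, then $(w,d)=(w^*,d^*)$.
\item[(b)] If $\delta$ is small, then for every rational linear form $\ell$ with bounded coefficients, there are bounded rationals $c_i\ge1$ with $\sum_ic_i\ell_i(\xi)=\ell(\xi)+O(|\xi|^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider $(w,d)$ near $\OO$, with $\sum w_v=1$ and $\sum w_uw_vd_{uv}=1$. We allow $d$ to be negative on special edges. Let $\lambda$ be the distance from $(w^*,d^*)$, let $\eta$ be the maximum of $0$ and of all $\bar T_i^*-1$, and set $\eta'=\eta+\lambda/k$. In this paragraph, constants do not depend on $k$. The quantity $\bar\Pi$ is bounded away from zero and equals $1+O(\lambda)$. So the first three kinds of tests give $d_{uv}\le d^*_{uv}+O(\eta')$ and $\deg_v\le1+O(\eta')$. Since $\sum w_v\deg_v=1$, we get $|\deg_v-1|=O(\eta')$. Since $U^*$ is regular,
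\[\sum_{u,v}w^*_uw_v(d_{uv}-d^*_{uv})=\sum_uw_u^*\deg_u-1=O(\eta'),\]
and so $|d-d^*|=O(\eta')$. The fourth kind now gives $w_v\le w_v^*+O(\eta')$, and so $|w-w^*|=O(\eta')$. Thus $\lambda=O(\eta+\lambda/k)$, and $\lambda=O(\eta)$ for large $k$. This proves (a).

It also shows that, on the tangent space of the manifold given by the two equations, zero lies in the interior of the convex hull of the differentials of the $\bar T^*_i$ at $(w^*,d^*)$. This persists at nearby base points. As $\xi$ is within $O(|\xi|^2)$ of the tangent space at the base point, (b) follows.
\end{proof}

Fix such $k$. Set $h_u(x)=\int U(x,y)\rho_u(y)\dif y$, $h=(h_u)_{u\in V(G)}$ and $\bar h=\sum_uh_u$. On models, $h$ is equal to $h^v=(w^0_ud^0_{uv})_u$ on $V_v$, and $\bar h=1$. Let $m=|V(G)|$. For each map $j:V(G)\to V(G)$, define
\[\psi_j=\eta\prod_{v\in V(G)}\big(h_{j(v)}-h^v_{j(v)}\bar h\big)\qquad\text{and}\qquad\Phi_j^\pm=\bar h^m\pm\psi_j,\]
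where the rational constant $\eta>0$ is so small that $\Phi_j^\pm$ has positive coefficients as a polynomial in $h$. On models, $\Phi_j^\pm=1$. Observe that
\begin{equation}\label{eq:psi}
\sum_j\psi_j^2=\eta^2\prod_v|h-\bar h\,h^v|^2 .
\end{equation}

\begin{lemma}\label{lem:growth}
There is $\delta>0$ such that, for each base point within $\delta$ of $(w^*,d^*)$, some positive expression $Q_1$ has the same value $Q_1^0$ on all models and satisfies $Q_1\ge Q_1^0+\EE$ on all $\delta$-close kernels.
\end{lemma}

\begin{proof}
Below, $c$ and $C$ denote positive constants that do not depend on the integers $r$ and $s$, while $C_r$ may depend on $r$. Let $x\in V_v$ and $v'\ne v$. By Lemma~\ref{lem:frame}(b), some neighbour of $v'$ in $R$ is not adjacent to $v$ in $G$. Hence $|h(x)-\bar h(x)h^{v'}|\ge c\bar h(x)$, and \eqref{eq:psi} gives $\sum_j\psi_j^2\ge c\bar h^{2m-2}|h-\bar hh^v|^2$ on $V_v$. Use the inequalities
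\[(\Phi_j^+)^r+(\Phi_j^-)^r\ge2\bar h^{mr}+r(r-1)\bar h^{m(r-2)}\psi_j^2\quad\text{and}\quad\bar h^{mr}\ge1+mr(\bar h-1).\]
Distinguishing whether or not $|\bar h-1|\le1/(10mr)$, we obtain on $V_v$ that
\begin{equation}\label{eq:pointwise}
\frac1r\sum_{j,\pm}\big((\Phi_j^\pm)^r-1\big)\ge2m^{m+1}(\bar h-1)+cr|h-h^v|^2-C_r(\bar h-1)^2 .
\end{equation}

We estimate the integrals of the three terms. Each tile of $D$ has operator norm $o(1)$. By \eqref{eq:rho}, the difference $h_u-w^0_u\Pi\bar U_u$ therefore has squared $L^2$-norm $o(\EE)$. Since $\deg=\sum_uw_u\bar U_u$, it follows that
\begin{gather*}
\sum_v\int_{V_v}|h-h^v|^2\ge cE_1-o(\EE),\\
\|\bar h-1\|_2^2\le2\|\deg-1\|_2^2+O(|\xi|^2)+o(\EE).
\end{gather*}
Here $\|\deg-1\|_2^2=t(K_{1,2},U)-1$. Moreover, $\int\bar h=\Pi+\int(\rho-1)(\deg-1)$, which is $1$ plus a rational linear form in $\xi$, up to an error $O(|\xi|^2)+\NG$. Let $A$ be the integral of $\frac1r\sum(\Phi^\pm_j)^r$ plus a large multiple of $t(K_{1,2},\cdot)$, and let $A^0$ be its value on models. Then
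\[A-A^0\ge\ell(\xi)+(cr-C)E_1-C_r|\xi|^2-o(\EE),\]
where the rational linear form $\ell$ does not depend on $r$.

Choose $c_i$ for the form $-\ell$ by Lemma~\ref{lem:tests}(b), and let $B=\frac1s\sum_ic_iT_i^s$. By \eqref{eq:tests}, $T_i^s=1+s(T_i-1)+\binom s2\ell_i(\xi)^2+o(\EE)$. By Lemma~\ref{lem:tests}(b), $\sum_i\ell_i(\xi)^2\ge c|\xi|^2$. Hence
\[B-B^0\ge-\ell(\xi)+(cs-C)|\xi|^2+cE_2-CE_1-o(\EE).\]
Choose $r$ large, then $s$ large, and finally $\delta$ small. A multiple of $A+B$ has the required property.
\end{proof}

\subsection{Absorbing arbitrary graphs}

Fix $\delta$ from Lemma~\ref{lem:growth}. In this subsection, the base point is fixed and so close to $(w^*,d^*)$ that all models are $\delta$-close. All functions are defined on $\delta$-close kernels. A positive expression $Q$ is \emph{locally exact} if it has the same value $Q^0$ on all models and $Q\ge Q^0$. A graph is \emph{absorbable} if it appears in a locally exact expression.

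\begin{proposition}\label{prop:absorb}
Every admissible graph is absorbable.
\end{proposition}

Let $\II$ be the set of functions $f$ such that $|f|\le Q-Q^0$ for some locally exact $Q$. By Lemma~\ref{lem:growth}, $\II$ contains every function that is $O(\EE)$. Let $\LL$ be the set of sums of an element of $\II$ and a rational linear combination of densities of absorbable graphs. Locally exact expressions are closed under sums and products, so $\LL$ is an algebra over $\mathbb Q$.

By \eqref{eq:tests} and Lemma~\ref{lem:tests}(b), adding to $T_i$ a positive combination of tests and a large multiple of $Q_1$ gives a locally exact expression. So all tests are in $\LL$. The same two statements then show that the coordinates of $\xi$ are in $\LL$. Taylor expansion gives $\Pi,\Pi^{-1}\in\LL$.

\begin{lemma}\label{lem:criterion}
Let $f=\Pi^{-j}P+l$, where $P$ is a positive expression, $j\ge0$ and $l\in\LL$. If $f\ge0$ and $f$ vanishes on models, then $f\in\II$ and all graphs in $P$ are absorbable.
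\end{lemma}

\begin{proof}
Write $\Pi^jl=l_1+l_2$, where $l_1$ is a combination of absorbable graphs and $l_2\in\II$. Take a locally exact $Q$ such that $Q+l_1$ is a positive expression and $Q-Q^0\ge|l_2|$. The positive expression $P+l_1+2Q$ is at least $\Pi^jf+2Q^0$, with equality on models.
\end{proof}

Let $\mu_v$ be the probability measure proportional to $\rho_v(x)\dif x$. A \emph{coloured graph} is a graph $F$ with a homomorphism to $G$. Let $t_\mu(F)$ be the integral of $\prod_eU$ when each vertex is distributed according to the measure $\mu_v$ of its colour. Let $\tilde t(F)$ be the same integral for $U-d^0$ in place of $U$.

We allow one vertex $x$ of $F$ to carry a \emph{mark}, which contributes the factor $\rho(x)$ to $t_\mu$ and the factor $\rho(x)-1$ to $\tilde t$. We treat a mark as a non-special pendant edge whose leaf has no variable. By pinning all vertices, and a marked vertex twice, every positive combination of functions $t_\mu(F)$ can be written as $\Pi^{-j}P$. So Lemma~\ref{lem:criterion} applies to such combinations, and its conclusion puts each term in $\LL$.

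By \eqref{eq:star} and \eqref{eq:rho}, integrating out a leaf in $\tilde t$ gives a function of squared $L^2$-norm $O(\EE)$. The same is true for integrating out a vertex that has a mark or two edges over $E(R)$. In particular, $t_\mu(F)\in\LL$ if $F$ is a single edge, a marked vertex, or a path with two edges.

On the special tile $V_{(X,\alpha)}\times V_{(Y,\beta)}$, let $\widehat U=(U-\eps)/\sigma_{\alpha\beta}$. On the model of $\Delta$, this is $\Delta_{XY}$ for all $\alpha$ and $\beta$.

\begin{lemma}\label{lem:twins}
Let $X$ be a sort, and let $y_1,\ldots,y_j$ range over given special parts on the opposite side. Set $S_\alpha=\int\prod_i\widehat U(x,y_i)\dif\mu_{(X,\alpha)}(x)$. Then $\|S_\alpha-S_{\alpha'}\|_2^2\in\II$ for all $\alpha$ and $\alpha'$.
\end{lemma}

\begin{proof}
Let $\alpha\ne\alpha'$. Set $\nu(x)=\sum_v\int U(x,y)\dif\mu_v(y)$, where $v$ ranges over the special vertices on the opposite side. The product $\sigma_{\alpha\beta}\sigma_{\alpha'\beta}$ takes both signs as $\beta$ varies. So there are positive rationals $\lambda_\beta$ with $\sum_\beta\lambda_\beta\sigma_{\alpha\beta}\sigma_{\alpha'\beta}=0$. For $x\in V_{(X,\alpha)}$ and $x'\in V_{(X,\alpha')}$, set
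\[\Theta(x,x')=1+\nu(x)+\nu(x')+\sum_{Y,\beta}\lambda_\beta\int U(x,y)U(x',y)\dif\mu_{(Y,\beta)}(y).\]
This function is constant on models, and $\iint\Theta\in\LL$. Apply Lemma~\ref{lem:criterion} to $\iint\Theta^i-(\iint\Theta)^i$ for every $i$. We get that $t_\mu(F)\in\LL$ whenever $F$ consists of two vertices coloured $(X,\alpha)$ and $(X,\alpha')$ and an independent set attached to them by special edges.

Next consider the vector
\[\varphi(x)=\big(\widehat U(x,\cdot),\ C(1+\nu(x))\big)\in\textstyle\bigoplus_vL^2(\mu_v)\oplus\mathbb R .\]
If the integer $C$ is large and $x,x'$ lie in the same part, then $\langle\varphi(x),\varphi(x')\rangle$ expands into rooted densities of $U$ with non-negative coefficients. Let $m_\alpha=\int\varphi^{\otimes j}\dif\mu_{(X,\alpha)}$. Then $\|m_\alpha\|^2$ and $\|m_{\alpha'}\|^2$ are positive combinations of functions $t_\mu$, and $\langle m_\alpha,m_{\alpha'}\rangle\in\LL$ by the previous paragraph. On models, $m_\alpha=m_{\alpha'}$. Lemma~\ref{lem:criterion} gives $\|m_\alpha-m_{\alpha'}\|^2\in\II$, and $S_\alpha-S_{\alpha'}$ is a component of $m_\alpha-m_{\alpha'}$.
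\end{proof}

\begin{lemma}\label{lem:special}
If all edges of a coloured graph $F$ are special, except possibly for one pendant edge or mark, then $t_\mu(F)\in\LL$.
\end{lemma}

\begin{proof}
We use induction on the number of edges, and we may assume that $F$ is connected and has at least two edges. A \emph{recolouring} changes the indices $\alpha$ of some vertices that are incident with special edges only. By induction, $t_\mu-\tilde t$ is in $\LL$ for $F$ and for all its recolourings.

For a set $I$ of vertices, consider the integral over the variables in $I$ of the product of $U-d^0$ over the edges meeting $I$. Call $I$ \emph{cancelling} if some positive rational combination of these integrals, over recolourings of $I$ including the original colouring, has squared $L^2$-norm in $\II$. A leaf is cancelling. Now suppose that all edges meeting $I$ are special. By Lemma~\ref{lem:twins}, applied to one vertex at a time, each recolouring gives the same function multiplied by the product of the factors $\sigma$ on these edges, up to an error of squared norm in $\II$. Hence, $I$ is cancelling if this product takes both signs. This is the case for a single vertex if the indices of its neighbours have a non-zero sum. It is always the case for the two ends of an edge, since the exponent of $-1$ has the form $\alpha\cdot\beta+\alpha\cdot\beta'+\alpha'\cdot\beta$ up to a constant, where $\alpha'$ and $\beta'$ are fixed.

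Suppose that $F$ has two disjoint cancelling sets with no edge between them. Combine their recolourings. By the Cauchy--Schwarz inequality, the resulting positive combination of the functions $\tilde t$ is in $\II$. The same combination of the functions $t_\mu$ is then in $\LL$, and Lemma~\ref{lem:criterion} with $f=0$ gives $t_\mu(F)\in\LL$.

Two leaves are such a pair of sets. If $F$ has a non-special pendant edge at a vertex $x$ and no other leaf, take its leaf and an edge avoiding $x$. So we may assume that all edges are special and that $F$ has a cycle. If a shortest cycle has length at least six, take two opposite edges of it.

It remains to consider a $4$-cycle $xyx'y'$. Let $s$ and $s'$ be the sums of the indices of the neighbours of $x$ and of $x'$. If both are non-zero, take $\{x\}$ and $\{x'\}$. In general, choose $\beta\notin\{s,s'\}$ and $\beta'\notin\{s,s',s+\beta,s'+\beta\}$ in $\FF_2^3$. Adding $\beta$ to the index of $y$, adding $\beta'$ to the index of $y'$, or doing both gives three colourings with non-zero sums. So their functions $\tilde t$ are in $\LL$. The alternating sum of the densities of $\widehat U$ over all four colourings is in $\II$, by Lemma~\ref{lem:twins} at $y$ and $y'$ and the Cauchy--Schwarz inequality. Hence $\tilde t(F)\in\LL$.
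\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:absorb}]
We first show that integrating out any end $x$ of a non-special edge in $\tilde t$ gives a function of squared norm in $\II$. The only new case is that $x$ has one edge over $uv\in E(R)$ and $j\ge1$ special edges. Let $x$ have colour $u$, and take $\varphi$ from the proof of Lemma~\ref{lem:twins}. The function in question is a multiple of a component of
\[m=\int\big(U(x,\cdot)|_{V_v}-d^0_{uv}\big)\otimes\varphi(x)^{\otimes j}\dif\mu_u(x),\]
which vanishes on models. In the expansion of $\|m\|^2$, the terms with two edges over $uv$ have non-negative coefficients. The other terms are in $\LL$ by Lemma~\ref{lem:special}. So $\|m\|^2\in\II$ by Lemma~\ref{lem:criterion}.

If a connected coloured graph $F$ is not covered by Lemma~\ref{lem:special}, it has two non-special edges, since every edge of $R$ has a non-special end. As $F$ is triangle-free, two of their ends are distinct and non-adjacent. Hence $\tilde t(F)\in\II$. By induction on the number of edges, $t_\mu(F)\in\LL$ for every coloured graph $F$ with at most one mark.

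Finally, let $F$ be an admissible graph. Split $t(F,U)$ according to the homomorphisms from $F$ to $G$, and write $1=\rho+(1-\rho)$ at every vertex. The terms with at least two factors $1-\rho$ are $O(\EE)$. In a term with one such factor, use $1-\rho=\rho-\rho^2+(1-\rho)^2$. So, up to $O(\EE)$, the density $t(F,U)$ is a combination of functions $t_\mu$ with at most one mark, multiplied by powers of $\Pi$. Thus $t(F,\cdot)\in\LL$, and Lemma~\ref{lem:criterion} with $f=0$ completes the proof.
\end{proof}

\subsection{From local to global minima}\label{sub:global}

We first show that a density can be made constant on models at a small cost.

\begin{lemma}\label{lem:complement}
For every admissible graph $F$, there is a positive expression $P_F$ such that $t(F,\cdot)+P_F$ has the same value on all models. This value is $t(F,U[0])+O(\eps)$, where the implicit constant does not depend on the base point.
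\end{lemma}

\begin{proof}
For a sorted graph $F'$, let $e(F')$ be its number of edges and $c(F')$ the dimension of its cycle space. We claim that, for each sign, there is a positive expression $P^\pm_{F'}$ such that $\pm t(F',\Delta)+P_{F'}^\pm(U[\Delta])$ does not depend on $\Delta$ and is $O(\eps^{e(F')-c(F')})$. If $F'$ is a forest, then $t(F',\Delta)$ is constant and we take zero. Otherwise, we use induction on the number of edges. For any choice of indices, the normalized density of the pinned graph $F'$ in $U[\Delta]$ is
\[\sum_{F''\subseteq F'}\eps^{e(F')-e(F'')}\,t(F'',\Delta)\prod_{e\in E(F'')}\sigma_e ,\]
where $F''$ ranges over spanning subgraphs. For $P^-_{F'}$, take all indices zero, and complete each term with $F''\ne F'$ to a constant by induction. For $P^+_{F'}$, choose an edge $e_0$ on a cycle, give its ends indices with scalar product one, and give the other vertices index zero. Multiply the density by $M/\eps$, so that the coefficient of $t(F',\Delta)$ is $-1$, and complete the other terms. A factor $1/\eps$ is lost only when $e_0\notin E(F'')$, and then $c(F'')<c(F')$. This proves the claim.

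The difference $t(F,U[\Delta])-t(F,U[0])$ is a combination, with bounded rational coefficients, of densities $t(F',\Delta)$ of sorted graphs with at least one edge. These graphs satisfy $e(F')-c(F')\ge1$, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:global}
The base point can be chosen so that the following holds. For every finite set of admissible graphs, some positive expression $Q$ involves all of them, has the same value $Q^0$ on all models, and satisfies $Q\ge Q^0$ on $\KK$. Moreover, equality holds only for coloured kernels with $\EE=0$.
\end{proposition}

\begin{proof}
For rationals $0\le a<b$, let
\[\varphi_s(t)=\big(t^s-sa^{s-1}t+(s-1)a^s\big)/b^s .\]
This polynomial is non-negative for $t\ge0$ and vanishes at $a$. As $s\to\infty$, its only negative coefficient tends to zero, and its values tend to infinity uniformly on $[b',\infty)$ for every $b'>b$. We will add penalties of this form to a locally exact expression $Q'$.

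\emph{Kernels near $U^*$.} Let $\BB$ be a small neighbourhood of $U^*$ in $\KK$ in the cut distance. It can be chosen independently of the base point, provided that the base point is close enough to $(w^*,d^*)$. For $U\in\BB$, after a rearrangement, $\rho_v$ is $L^1$-close to the indicator of the $v$-th part of $U^*$. Hence, $h$ is $L^1$-close to $h^v$ on this part, and $\bar h$ is uniformly close to $\deg$.

Say that $x$ has \emph{type} $v$ if $h(x)$ is within a small fixed distance of $h^v$. Let $\nu_1$ be the measure of the vertices with no type. Let $\nu_2$ be the integral of $U$ over the pairs whose types do not form an edge of $G$. Delete these pairs and all edges at vertices with no type, and rescale to edge density one. If $\BB$ is small enough, the result $U'$ is a $\delta$-close coloured kernel, and $\|U-U'\|_1=O(\nu_1+\nu_2)$. So
\begin{equation}\label{eq:loss}
Q'(U)\ge Q'(U')-C(\nu_1+\nu_2),
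\end{equation}
where $C$ depends on $Q'$. For $uv\notin E(G)$, including $u=v$, the integral
\[\iint U(x,y)\prod_{u'\in N_R(u)}h_{u'}(x)\prod_{v'\in N_R(v)}h_{v'}(y)\dif x\dif y\]
is a multiple of the density of a graph with no homomorphism to $G$. These integrals vanish on models, and their sum is at least a constant times $\nu_2$. By \eqref{eq:psi}, there is a rational constant $\eta'>0$ such that each vertex with no type satisfies $|\deg(x)-1|\ge\eta'$ or $\Phi^\pm_j(x)\ge1+2\eta'$ for some $j$ and some sign. Add to $Q'$ large multiples of the displayed integrals and of $t(K_{1,2},\cdot)$, and add $\sum_{j,\pm}\int\varphi_s(\Phi^\pm_j)$ with $a=1$, $b=1+\eta'$ and $s$ large. Each added term is minimized on $\KK$ by all models, and together they exceed their minimum by at least $(C+1)(\nu_1+\nu_2)$ on $\BB$.

\emph{Kernels far from $U^*$.} By Lemmas~\ref{lem:optimal} and~\ref{lem:tests}(a) and the compactness of $\KK$, there are $\delta_1>0$ and finitely many graphs $F_j$ with no homomorphism to $R$ such that every $U\in\KK$ with
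\[t(F_j,U)\le\delta_1,\qquad t(C_{2g},U)\le t(C_{2g},U^*)+\delta_1,\qquad T^*_i(U)\le1+2\delta_1\]
for all $i$ and $j$ lies in $\BB$. Replacing $F_j$ by three disjoint copies and decreasing $\delta_1$, we may assume that $F_j$ is admissible. Consider the expressions $t(F_j,\cdot)+P_{F_j}$, $t(C_{2g},\cdot)+P_{C_{2g}}$ and $T_i$, with thresholds $\delta_1$, $t(C_{2g},U^*)+\delta_1$ and $1+\delta_1$. We now fix the base point. By Lemma~\ref{lem:complement}, if it is close enough to $(w^*,d^*)$, each of these expressions $X$ has a constant value on models that is below its threshold. Also, $|T_i-T_i^*|\le\delta_1$ on $\KK$, so some $X$ exceeds its threshold at every $U\notin\BB$. Add the penalties $\varphi_s(X)$, where $a$ is the value of $X$ on models, $b$ lies strictly between $a$ and the threshold, and $s$ is large. The total then exceeds its value on models everywhere outside $\BB$.

It remains to choose $Q'$. By Proposition~\ref{prop:absorb}, we can take it to be the sum of $Q_1$ and a locally exact expression that involves the prescribed graphs and all graphs in the expressions $X$ and $\int\Phi^\pm_j$. For large $s$, the negative coefficients of the penalties are absorbed by $Q'$, and the total $Q$ is a positive expression. By \eqref{eq:loss}, $Q\ge Q^0$ on $\KK$, and equality requires $U\in\BB$, $\nu_1=\nu_2=0$ and $\EE=0$.
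\end{proof}

\subsection{Proof of Theorem~\ref{thm:positive}}

We first choose the parameters in Subsection~\ref{sub:balanced}. Let $q_0=3/(2M)$, and let $\Delta^c$ be the system whose only non-zero tile is the compensator with amplitude $c$. Then $J(q_0U[\Delta^c])$ is a polynomial in $c$. It is not constant, because the coefficient of $c^{36}$ is the density of $K_{6,6}$ in a non-zero kernel, which is positive. Choose $c_0$ and $c_1$ so that its value at $c=c_0+c_1s$ has a positive derivative with respect to $s\in[0,1]$.

The other tiles of $\Delta(\mathcal Z,s)$ and their derivatives with respect to $s$ have $L^1$-norm $O(\tau)$. So we can fix a small $\tau$, a short open interval $I\ni q_0$, a rational $J^0>0$ and $\eta>0$ with the following property. For every $q\in I$ and every $\mathcal Z$, the function $s\mapsto J(qU[\Delta(\mathcal Z,s)])$ is strictly increasing and its range contains $[J^0-\eta,J^0]$. Let $z_0$ be a rational affine function of $q$ that maps a closed interval $I'\subseteq I$ onto $[-1,1]$.

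We write a graphon of edge density $q\in I$ as $qU$, where $U\in\KK$. If $U$ is coloured and $\EE=0$, then the density of a sorted graph in $\widehat U$, for any choice of indices, is a fixed rational combination of densities of pinned graphs. Using these combinations, let $f(q,U)$ be the sum of the squares of polynomials expressing the following conditions.
\begin{enumerate}
\item[(i)] The system formed by $\widehat U$ on the parts of index zero satisfies the constraints of Lemma~\ref{lem:balanced}.
\item[(ii)] For each sorted graph with at most $k_0$ vertices, its density in $\widehat U$ does not depend on the choice of indices.
\end{enumerate}
Here $k_0\ge4$ bounds the orders of the graphs needed to express (i) and the value $s$.

Suppose that $U$ is coloured, $\EE=0$, $f(q,U)=0$ and $qU\le1$. The system in (i) is balanced, so it is weakly isomorphic to some $\Delta(\mathcal Z,s)$. We claim that, if the solution $\mathcal Z$ for $z_0$ is unique, then $U$ is weakly isomorphic to $U[\Delta(\mathcal Z,s)]$.

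In the system from (i), replace one part $V_{(X,0)}$ by $V_{(X,\alpha)}$, or by the equal mixture of these two parts. The tiles involved have $\sigma=1$, so the new systems are balanced and satisfy $q(\eps+\Delta)\le1$. By (ii), they satisfy the constraints with the same value $s$. So all three systems are weakly isomorphic. The density of $K_{2,j}$, with two vertices in $X$ and $j$ vertices in the union of the opposite sorts, is the squared norm of the $j$-th moment of a random row. By the strict convexity of the squared norm, the rows of $V_{(X,0)}$ and of $V_{(X,\alpha)}$ to the parts of index zero have the same moments, and hence the same distribution.

By coupling, we can therefore regard all eight copies of each sort as one probability space, in such a way that the tiles of $\widehat U$ for any pair of sorts satisfy $\widehat U_{\alpha0}=\widehat U_{00}=\widehat U_{0\beta}$. Let $A=\widehat U_{\alpha\beta}$ and $B=\widehat U_{00}$. Condition (ii) for $C_4$ gives $\langle A,BB^TB\rangle=\|B\|_4^4=\|A\|_4^4$, where $\|\cdot\|_4$ is the Schatten norm. The equality case of H\"older's inequality yields $A=B$. This proves the claim.

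The function $f(q,U)+(J(qU)-J^0)^2$ is a polynomial in $q$, say of degree $D$, whose coefficients are rational combinations of densities of admissible graphs in $U$. Take $Q$ from Proposition~\ref{prop:global} and scale it so that its coefficients exceed the absolute values of all these coefficients. Let $D'$ exceed the number of edges of every graph in $Q$, and define
\[P(qU)=q^{D'}\Big((1+q+\cdots+q^D)\,Q(U)+f(q,U)+\big(J(qU)-J^0\big)^2\Big).\]
Since $q=t(K_2,qU)$ and $t(F,U)=q^{-e(F)}t(F,qU)$, this is a positive expression in the graphon $qU$. Completing the square, we get $P+\gamma J\ge\phi(q,\gamma)$, where
\[\phi(q,\gamma)=q^{D'}(1+q+\cdots+q^D)\,Q^0+\gamma J^0-\gamma^2/(4q^{D'}).\]
Equality holds if and only if $Q(U)=Q^0$, $f(q,U)=0$ and $J(qU)=J^0-\gamma/(2q^{D'})$. Choose $\gamma_0$ so small that $\phi>0$ and $\gamma_0/(2q^{D'})\le\eta$ on $I$.

The first condition implies $\EE=0$, which gives (a). The second implies that $z_0$ has a solution, which gives (c) by Lemma~\ref{lem:decode}. For (b), take the value $q\in I'$ that corresponds to the number $z_0$ provided for $W_F$ by Lemma~\ref{lem:decode}. The first two conditions say exactly that $U$ is weakly isomorphic to $U[\Delta(\mathcal Z,s)]$ for some $s$, and the third holds for exactly one $s$. The graphon $qU$ is equal to $W_F$ between the corners of $V_{(A,0)}$ and $V_{(B,0)}$.\qed

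\section{Passing to a single graph}\label{sec:single}

Take $P$ from Theorem~\ref{thm:positive}. Scaling $P$, $\phi$ and $\gamma_0$, we may assume that $P=\sum_Fm_F\,t(F,\cdot)$ with positive integers $m_F$. Every graph $F$ in $P$ has an edge. By adding isolated vertices, we may assume that all of them have the vertex set $\{1,\ldots,n\}$, where $n$ is as large as we wish, and contain the edge $\{n-1,n\}$.

\subsection{The graph $H$}

With each $F$ we associate a \emph{gadget}, which contains a distinguished clique, its \emph{palette}. If $F$ is bipartite, the gadget is $F$ itself and the palette is one of its edges.

Otherwise, the gadget has $6n$ vertices, arranged in rows $1,\ldots,n$ and in columns indexed by $\mathbb Z_{n-2}\cup\{*\}$. Row $i$ has one vertex in each of the columns $i,i+1,\ldots,i+4$ and $*$. Any two vertices in different rows and different columns are adjacent. The column $*$ induces $F$, and there are no other edges. The palette consists of the vertices $(i,i)$ for $i\le n-2$ and the vertices $(n-1,*)$ and $(n,*)$. Note that any two rows induce one of the graphs $J_j$.

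\begin{lemma}\label{lem:gadget}
Let $F$ be admissible and not bipartite. Suppose that its gadget is partitioned into $n-2$ independent sets and a set $X$ containing no triangle. Then either $X$ is the column $*$ and the other sets are the other columns, or $X$ is the union of two rows and the other sets are the other rows.
\end{lemma}

\begin{proof}
A \emph{line} is a row or a column. Each independent set lies in a line. The set $X$ has no three vertices in distinct rows and distinct columns, so it lies in two lines by K\H onig's theorem. Assign one line to each independent set and two lines to $X$; if $X$ lies in the column $*$, assign this column to it twice. We get a list of $n$ lines covering all vertices. Let $S$ be the set of rows not on the list. If $S$ is empty, we have the second outcome.

Otherwise, the list contains $*$ and every column meeting a row from $S$. The rows from $S$ have at least $|S|-2$ distinct residues, so they meet at least $\min(|S|+2,n-2)$ columns other than $*$. The list has room for only $|S|-1$ such columns. Hence, it consists of all $n-1$ columns and one more line. If $X$ lies in $*$, we have the first outcome.

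If $X$ has a vertex outside $*$, this vertex is adjacent to all but at most one vertex of $*$. So the part of $X$ in $*$ is independent after deleting one vertex. At most one more vertex of $*$ is covered by a row, and $*$ is listed at most twice. Thus $F$ is bipartite after deleting at most two vertices. This contradicts its admissibility.
\end{proof}

In particular, the palette colouring of such a gadget has exactly one extension to a proper $n$-colouring, namely the colouring by rows. For any gadget, let $i_F$ be the number of extensions of the palette colouring to a proper colouring with the same colours.

Take $m_Fi_F$ copies of the gadget of each $F$ in $P$. Let $c=n^2\sum_Fm_F$. Add bipartite gadgets $J_0,\ldots,J_6$ so that, for each $j$, the number of added gadgets $J_j$ plus the number of pairs of rows inducing $J_j$ is exactly $c$. Join every palette vertex to all vertices of all other gadgets, and call the resulting graph $H'$. The palettes form a clique; let its order be $r+2$. The graph $H'$ is $(r+2)$-colourable. Finally, let
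\[H=H'\cup N\cdot K_3\]
be the disjoint union of $H'$ and $N$ triangles, where $N$ will be chosen last.

\begin{lemma}\label{lem:evaluate}
There are $C>0$ and a polynomial $A_0$ with non-negative coefficients such that the following holds. If $W$ is the join with $\alpha_1=\cdots=\alpha_r=\alpha$, with $\beta=x\alpha$, and with a graphon $U$ of edge density $q$, then
\[t(H',W)\ge C\alpha^{|V(H')|}\big(x^nP(U)+cx^{12}J(U)+A_0(x,q)\big).\]
Equality holds if $U$ is regular and triangle-free.
\end{lemma}

\begin{proof}
The density $t(H',W)$ is the sum of $\alpha^{|V(H')|}x^{|X|}t(H'[X],U)$ over all ordered partitions of $V(H')$ into $r$ independent sets and a set $X$. The terms in which $X$ contains a triangle are non-negative, and they vanish if $U$ is triangle-free. In each other term, $X$ contains exactly two palette vertices and each independent set contains exactly one.

Suppose that these two vertices lie in different gadgets. Then $X$ meets no other gadget and is independent within each of the two, so it induces a double star. Its density is at least $q^{|X|-1}$, with equality if $U$ is regular. These terms form $A_0$.

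Now suppose that both vertices lie in one gadget. Then $X$ lies in this gadget, and every other gadget is properly coloured with the colours of its own palette. If the gadget is bipartite, $X$ is the whole gadget. Otherwise, $X$ is given by Lemma~\ref{lem:gadget}. Let $C$ be $r!$ times the product of the numbers $i_F$ over all gadgets. Each possible $X$ in a gadget of $F$ occurs in $C/i_F$ partitions. As the graphs $J_j$ are connected and have twelve vertices, these terms sum to $C\alpha^{|V(H')|}(x^nP(U)+cx^{12}J(U))$.
\end{proof}

\subsection{The structure of minimizers}

For $q\in(0,1/2)$, let $a>b>0$ be given by $(r+1)a+b=1$ and $2ab=q(a+b)^2$. Let $p(q)=1-(r+1)a^2-b^2$; this function is strictly increasing. We call $(\beta,q)=(a+b,q)$ the \emph{Razborov point} for the edge density $p(q)$. The ratio $x=(a+b)/a$ exceeds one and does not depend on $r$. Fix a closed interval $I''\subseteq I$ with $I'$ in its interior. Since $c=O(n^2)$, we can fix $n$ so that
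\[\gamma=c\,x^{12-n}\le\gamma_0\]
in a neighbourhood of the Razborov points with $q\in I''$.

In this neighbourhood, put $\alpha=(1-\beta)/r$ and $x=\beta/\alpha$. Let $T(\beta,q)$ be the triangle density of the corresponding join with a triangle-free $U$, and let
\[A(\beta,q)=C\alpha^{|V(H')|}\big(x^n\phi(q,\gamma)+A_0(x,q)\big).\]
By Theorem~\ref{thm:positive} and Lemma~\ref{lem:evaluate}, every join $W$ with these parameters satisfies
\begin{equation}\label{eq:join}
t(K_3,W)\ge T(\beta,q)\qquad\text{and}\qquad t(H',W)\ge A(\beta,q).
\end{equation}
Equality in the second inequality holds exactly when $U$ is $(q,\gamma)$-tight, and then it also holds in the first.

On the curve of parameters with edge density $p$, the Razborov point is a non-degenerate minimum of $T$. Indeed, change the variables to $a'>b'$ with $a'+b'=\beta$ and $2a'b'=q\beta^2$. The problem becomes that of minimizing $r\alpha^3+a'^3+b'^3$ with $r\alpha+a'+b'$ and $r\alpha^2+a'^2+b'^2$ fixed. At $(a,a,b)$, tangent vectors have last coordinate zero, and the Hessian of the Lagrangian in the first two coordinates is $3(a-b)\operatorname{diag}(r,1)$.

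Apply the implicit function theorem to $\log T+N^{-1}\log A$. For large $N$ and all $p\in p(I'')$, the function $T^NA$ has a unique minimum on this curve in a fixed neighbourhood of the Razborov point. Denote the minimum by $\psi_N(p)$, and the point where it is attained by $(\beta_N(p),q_N(p))$. These functions are analytic in $p$, and the point converges uniformly to the Razborov point as $N\to\infty$.

\begin{lemma}\label{lem:structure}
If $N$ is large, then $g_H(p)\ge\psi_N(p)$ for all $p\in p(I'')$. The graphons $W$ of edge density $p$ with $t(H,W)=\psi_N(p)$ are, up to weak isomorphism, exactly the joins with equal $\alpha_i$, with $\beta=\beta_N(p)$, and with $U$ tight for $q_N(p)$ and the corresponding $\gamma$.
\end{lemma}

\begin{proof}
Consider any sequence of values $N\to\infty$, edge densities $p_N\in p(I'')$, and minimizers $W_N$ with $t(H,W_N)\le\psi_N(p_N)$. By \eqref{eq:join}, it suffices to show that, along a subsequence, $W_N$ is a join with equal $\alpha_i$ whose parameters tend to a Razborov point. We may assume that $p_N\to p$ and, after rearranging, that $W_N\to W$ in the cut norm.

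\emph{The limit.} The edge densities exceed the Tur\'an density of $K_{r+2}$ by a constant, so $t(H',W_N)$ is bounded away from zero. Compare $t(H,W_N)$ with the value of $T^NA$ at the Razborov point for $p_N$, where $T$ is the minimum triangle density. We find that $t(H',W_N)$ is at most the value of $A$ there, and that $W$ minimizes the triangle density. By Theorem~\ref{thm:PR}, $W$ is a join with parts $V_1,\ldots,V_r$ of measure $a$, a part $V_0$ of measure $a+b$, and a triangle-free $U$. By \eqref{eq:join}, $U$ is tight. So it has the properties in Theorem~\ref{thm:positive}(a).

\emph{First order conditions.} These are perturbed versions of the conditions in~\cite{Raz}. Let $\lambda=ra$ and $k_N(x,y)=\int W_N(x,z)W_N(z,y)\dif z$. On a subset of $V_0^2$ of positive measure, $W$ is bounded away from $0$ and $1$, and the codegree in $W$ is $\lambda$. The codegrees converge in $L^2$. Hence, there is a symmetric set of measure bounded below on which $k_N=\lambda+o(1)$ and $W_N$ is bounded away from $0$. There is also such a set on which $W_N$ is bounded away from $1$. Using these sets, we can correct any infinitesimal change of the edge density at the price of $3\lambda+o(1)$ triangles per unit.

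The graphon $W_N$ minimizes $\log t(K_3)+N^{-1}\log t(H')$. Consequently, along a perturbation for which the derivatives of $t(K_2)$ and $t(H')$ are $O(\eta)$, the derivative of $t(K_3)-3\lambda t(K_2)$ is at least $-o(\eta)$. Changing the values of $W_N$ on a set of pairs gives
\begin{equation}\label{eq:edge}
k_N\le\lambda+o(1)\text{ where }W_N>0,\qquad k_N\ge\lambda-o(1)\text{ where }W_N<1 .
\end{equation}
Let $t_x$ be the density of triangles rooted at $x$. Decreasing the weight of a set of vertices shows that $t_x/2-\lambda\deg(x)$ exceeds its average by at most $o(1)$. All these estimates are uniform outside a null set.

\emph{Vertices.} For a vertex $x$, let $f=W_N(x,\cdot)$, $g_i=a-\int_{V_i}f$, $g=\sum_{i=1}^rg_i$ and $u=\int_{V_0}f$. Up to $o(1)$ and an additive constant, $t_x/2-\lambda\deg(x)$ is equal to
\[\sum_{i<j}g_ig_j+g(a-u)+\frac12\iint_{V_0^2}f(y)W(y,z)f(z)\dif y\dif z .\]
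This quantity is zero for all rows of $W$, so its average over the rows of $W_N$ is $o(1)$. The degrees of $W$ inside $V_0$ are all equal to $d=2ab/(a+b)$. So the last term is at least $d\max(u-\frac{a+b}2,0)$, and
\[\Xi=\sum_{i<j}g_ig_j+g(a-u)+d\max\Big(u-\frac{a+b}2,0\Big)\le o(1).\]
If $u\le a$, then $\Xi\ge0$, with equality only if $g=0$ and $u\le(a+b)/2$. If $u>a$, we use $\sum_{i<j}g_ig_j\ge a(g-a)$ and $u-a\le b<a$ to get
\[\Xi\ge d\Big(u-\frac{a+b}2\Big)-a(u-a)\ge0 .\]
Here equality holds throughout only if $u=a+b$, one $g_i$ equals $a$, and the others are zero.

By compactness, almost every vertex of $W_N$ is of one of the following types, up to errors $o(1)$. A vertex of type $i\ge1$ misses $V_i$ and is adjacent to everything else. A vertex of type $0$ is adjacent to $V_1\cup\cdots\cup V_r$ and to at most half of $V_0$. The set of vertices of type $i$ differs from $V_i$ in measure $o(1)$.

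\emph{Edges.} Up to $o(1)$, two vertices of the same type $i\ge1$ have codegree $ra+b>\lambda$. Two vertices of different types have codegree at most $(r-1)a+(a+b)/2<\lambda$. By \eqref{eq:edge}, $W_N$ is $0$ on the former pairs and $1$ on the latter. So $W_N$ is a join, and its parameters tend to the Razborov point.

Finally, move measure from the first part to the second. The derivative of $t(K_3)-3\lambda t(K_2)$ is $(\alpha_1-\alpha_2)(6(b-a)+o(1))$. The densities $t(K_2)$ and $t(H')$ are symmetric polynomials in the $\alpha_i$, so their derivatives are $O(|\alpha_1-\alpha_2|)$. Both directions of the move are allowed, and therefore $\alpha_1=\alpha_2$. In the same way, all $\alpha_i$ are equal.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}}

Fix $N$ so large that Lemma~\ref{lem:structure} holds and the range of the continuous function $q_N$ contains $I'$. This fixes the graph $H$.

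\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $W_F$, take $q\in I'$ from Theorem~\ref{thm:positive}(b), and choose $p$ with $q_N(p)=q$. The tight graphon $U$ for $q$ and the corresponding $\gamma$ exists and is unique. By Lemma~\ref{lem:structure}, its join is the unique minimizer at the edge density $p$. It contains $W_F$ because $U$ does.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Part (a) is immediate.

For (b), let $W'$ be the graphon from~\cite{GKK}, for which $T(W')$ contains a copy of $[0,1]^\infty$. Let $\vartheta:[0,1)\to[0,1)$ map each interval $[1-2^{-k},1-2^{-k-1})$ affinely onto $[0,1)$. Apply the construction to $W_F(x,y)=W'(\vartheta(x),\vartheta(y))$. Consider the vertices in the corner of $V_{(A,0)}$ with coordinate $a>1/2$. The unknown $v'$ is constant on them. So the row of such a vertex in the minimizer $W$ has the form $\Gamma(a,W_F(a,\cdot))$, where $\Gamma:[1/2,1]\times L^1\to L^1$ is continuous, and injective in its second argument. For $f\in T(W')$, every neighbourhood of $\Gamma(1,f\circ\vartheta)$ contains the rows of a set of vertices of positive measure. This gives a continuous injection of $T(W')$ into $T(W)$, and hence into $\overline T(W)$. Its restriction to the compact set $[0,1]^\infty$ is an embedding.

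For (c), let $Z$ be the set of $p\in p(I'')$ with $g_H(p)=\psi_N(p)$. It is uncountable, since the constant graphons $W_F$ give different values of $z_0$. Suppose that $g_H$ is analytic near an accumulation point of $Z$. Then $Z$ contains an interval. Its image under the non-constant analytic function $q_N$ is an interval of edge densities of tight graphons, contradicting Theorem~\ref{thm:positive}(c). So $g_H$ is not analytic at any of the uncountably many accumulation points of $Z$.
\end{proof}

\section{Conclusion}

Theorem~\ref{thm:main} shows that the complex graphons of~\cite{GKK,CKM} do not depend on the freedom to prescribe many densities or to use negative coefficients. Comparable structures already occur as the unique solutions of the Erd\H os--Rademacher problem for one graph. A phenomenon of a similar kind has recently been found for hypergraph Tur\'an densities by Li and Liu~\cite{LL}, where the complexity is computational and the forbidden hypergraph varies.

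We mention three problems that the proof does not settle. The first is whether $H$ can be connected; our argument uses the triangles as separate components in order to apply Theorem~\ref{thm:PR}. The second is whether $W_F$ can be placed on a set $S\times S$. The third is whether an analogous statement holds for Ramsey multiplicity, i.e., whether the minimizer of $t(H,W)+t(H,1-W)$ can be unique and have a space of typical vertices of infinite dimension.

\end{document}
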